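\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\title[Rational orbits of spherical spaces]{Rational orbits of spherical homogeneous spaces\\ over fields of characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\kb}{\bar{k}}
\newcommand{\Gs}{\widetilde{G}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\adj}{\operatorname{adj}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
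\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\begin{document}

\begin{abstract}
We determine the $G(k)$-orbits on $X(k)$ for every spherical homogeneous variety $X$ of a quasi-split reductive group $G$ over any field $k$ of characteristic zero. The orbit set is the quotient of the set of rational points of a torus by explicit relations attached to the colors of $X$. For quadratic forms this is Witt's chain equivalence theorem. We deduce the classification of the spherical subgroups of $G$ up to rational conjugacy. For split $G$, we extend to all $X$ the theorems of Sylvester, Hasse--Minkowski and Serre on quadratic forms. For an arbitrary form of $G$, we reduce the problem to relative rank one, and we solve it over $p$-adic fields when $X$ has no roots of type (N).
\end{abstract}

\maketitle

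\section*{Introduction}

By Witt's chain equivalence theorem \cite{Witt}, two diagonal quadratic forms over a field $k$ are isometric exactly when one is obtained from the other by successive isometries involving two coefficients at a time. This is the usual way to see that the Hasse invariant and the Stiefel--Whitney classes are well defined. In geometric terms, it presents by generators and relations the set of $GL_n(k)$-orbits on the rational points of $GL_n/O_n$.

The same question arises for every spherical homogeneous space $X=G/H$. The orbit set $X(k)/G(k)$ is the kernel of $H^1(k,H)\to H^1(k,G)$. This gives an answer in terms of $H$ when, say, $k$ is $p$-adic and $H$ is connected \cite{Kott}, but over a general field it only restates the problem. Real symmetric spaces are treated in \cite{BJ,CFT1}. Over other fields, a problem of this kind is one of the steps left open in Helminck's classification of involutions \cite{Hel}, and it has been studied group by group; see e.g.\ \cite{BHJ,Hut}.

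For general spherical varieties, Sakellaridis \cite{Sak} described the open rational Borel orbits of split $p$-adic groups, and Knop and Zhgoon \cite{KZ} studied the orbits of minimal parabolic subgroups over perfect fields. Cupit-Foutou and Timashev \cite{CFT2} considered split groups over $\RR$. They showed that the open real Borel orbits are glued into $G(\RR)$-orbits by certain reflection operators, and that these generate a Weyl group action under a restriction on the spherical roots. Their work is our starting point.

Here we describe $X(k)/G(k)$ for all spherical $X$, all quasi-split $G$ and all fields of characteristic zero. Let $B=TU$ be a Borel $k$-subgroup of $G$. The role of the diagonal forms is played by the quotient $Z$ of the open $B$-orbit by $U$, which is a torsor under a quotient $A$ of the torus $T$. Each color $D$ of $X$, that is, each $B$-stable prime divisor, has a field of definition $k_D$ and yields a homomorphism $\nu_D:k_D^\times\to A(k)$. Our main result (Theorem~\ref{thm:main}) states that $X(k)/G(k)$ is the quotient of $Z(k)$ by the relations
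$$
z\sim tz\quad(t\in T(k)),\qquad\qquad z\sim\nu_D(c)z\quad(c\in C_D(z)).
$$
For most colors $C_D(z)$ is all of $k_D^\times$. The exceptions come from spherical roots proportional to $\alpha+\alpha'$, where $\alpha$ and $\alpha'$ are equal or Galois conjugate simple roots. For them, $C_D(z)$ is a set of values of an explicit form in two or three variables.

In Section~\ref{sec:chain} we prove, for any form of $G$, that rationally conjugate points are joined by a chain of moves of relative rank one (Theorem~\ref{thm:chain}). For split real groups this is the principle used in \cite[\S3.3]{CFT2}. For groups split by a quadratic extension, such chains were used by Chernousov \cite{Cher}; see \S\ref{ex:dynkin}.

In Section~\ref{sec:main} we compute the moves. They are given by the values of the equations of the colors, and we determine these values. The main theorem follows, and with it the classification of spherical subgroups up to $G(k)$-conjugacy (Corollary~\ref{cor:subgroups}). The existence of rational forms of such subgroups is due to Borovoi and Gagliardi \cite{BG}.

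In Section~\ref{sec:split} the group $G$ is split. The answer is then governed by a finite abelian group $\Phi$ and a subdiagram $E$ of the Dynkin diagram. The Weyl group of $E$ gives the real orbits, with no restriction on $X$ (Corollary~\ref{cor:real}). Over any field over which the colors are defined, it gives all mod $2$ cohomological invariants of the orbits (Theorem~\ref{thm:inv}). Over an algebraically closed base, the essential dimension of the orbits is the number of generators of $\Phi$ (Theorem~\ref{thm:ed}).

In Section~\ref{sec:arith} we classify the orbits of split groups over $p$-adic and number fields by a discriminant, Hasse invariants and signs (Theorem~\ref{thm:hasse}). We also find the orbits of every form of $G$ over $p$-adic and totally imaginary fields, provided that no spherical root is twice a simple root (Theorem~\ref{thm:forms}). Outside this case we have no explicit answer for groups that are not quasi-split. Section~\ref{sec:ex} contains examples.

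\section{Notation and basic material}\label{sec:basic}

Let $k$ be a field of characteristic zero with algebraic closure $\kb$ and Galois group $\Gamma$. Varieties are identified with their sets of $\kb$-points. If $e$ is an element of a finite $\Gamma$-set, then $\Gamma_e$ is its stabilizer and $k_e$ is the fixed field of $\Gamma_e$.

We use the following facts freely; see \cite[15.11, 18.3, 20.5]{Borel} and \cite[III.2.1]{Serre}. The $k$-points of a connected linear $k$-group are Zariski dense. If $V$ is a unipotent $k$-group, then $H^1(k,V)=1$, and a homogeneous $V$-variety over $k$ has exactly one $V(k)$-orbit of $k$-points. If $P$ is a parabolic $k$-subgroup of $G$, then $G(k)\to(G/P)(k)$ is onto.

Throughout, $G$ is a connected reductive $k$-group and $X$ is a homogeneous $G$-variety over $k$ with $X(k)\ne\varnothing$. The simply connected cover $\Gs$ of $[G,G]$ also acts on $X$. For a linear group $H$, we write $H^\flat$ for the common kernel of its characters over $\kb$.

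\subsection{Open rational Borel orbits}

Except in Section~\ref{sec:chain} and \S\ref{subsec:forms}, $G$ is quasi-split and $X$ is spherical. We fix a Borel subgroup $B=TU$ over $k$, with maximal torus $T$, unipotent radical $U$ and set of simple roots $S$, and a $\Gamma$-stable pinning. The fundamental weights are denoted by $\omega_\alpha$. For $J\subseteq S$, let $P_J\supseteq B$ be the corresponding parabolic subgroup, and let $G_J\subseteq\Gs$ be the simply connected group generated by the root subgroups for $\pm J$. Its standard Borel subgroup is $B_J=T_JU_J$.

Let $\OO$ be the open $B$-orbit in $X$ and $\pi:\OO\to Z=\OO/U$ the quotient map. A quotient $A$ of $T$ acts simply transitively on $Z$. Let $\Xi$ and $\Lambda$ be the character and cocharacter lattices of $A$. For $\chi\in\Xi$, let $f_\chi$ be a nonzero function on $Z$ with $f_\chi(az)=\chi(a)^{-1}f_\chi(z)$. We view it as a rational function on $X$.

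The map $\OO(k)\to Z(k)$ is onto and its fibers are the $U(k)$-orbits. Every $G(k)$-orbit is Zariski dense, so it meets $\OO(k)$. We thus have a surjection
$$
Z(k)\longrightarrow X(k)/G(k),
$$
and we write $z\sim z'$ if $z$ and $z'$ have the same image.

\subsection{Colors}

The set $\DD$ of colors consists of the irreducible components of $X\setminus\OO$; they are divisors since $\OO$ is affine. A color $D$ defines $\rho_D\in\Lambda$ by $\langle\rho_D,\chi\rangle=\operatorname{ord}_Df_\chi$, and hence a homomorphism
$$
\nu_D:k_D^\times\longrightarrow A(k),\qquad \nu_D(c)=\prod_{\sigma\in\Gamma/\Gamma_D}\rho_{\sigma D}(\sigma c).
$$
A simple root $\alpha$ \emph{moves} $D$ if $P_\alpha D\ne D$. Let $\DD_J$ be the set of colors moved by some root in $J$.

For $x\in\OO$, at most two points $Bg$ of $B\backslash P_\alpha\simeq\PP^1$ satisfy $gx\notin\OO$, and they correspond to the colors moved by $\alpha$ \cite[\S3]{Knop1}. The root $\alpha$ has \emph{type} (P) if there is no such point, (U) if there is one, (T) if there are two giving distinct colors, and (N) if there are two giving the same color. Let $\Sigma_X\subset\Xi$ be the set of spherical roots, normalized to be primitive in $\Xi$. We need the following result of Luna; see \cite[\S3]{Luna}, \cite[\S30.10]{Tim} or \cite{Knop2}.

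\begin{proposition}\label{prop:luna}
A simple root $\alpha$ has type \textup{(T)} if and only if $\alpha\in\Sigma_X$, and type \textup{(N)} if and only if $2\alpha\in\Sigma_X$. Two distinct roots moving the same color are both of type \textup{(T)} or both of type \textup{(U)}. Two distinct roots $\alpha,\alpha'$ of type \textup{(U)} move the same color if and only if they are orthogonal and $\alpha+\alpha'\in\Sigma_X\cup2\Sigma_X$; no third root then moves this color.
\end{proposition}

\section{Chains of rank one moves}\label{sec:chain}

In this section $G$ is arbitrary. Let $P\ne G$ be a minimal parabolic $k$-subgroup, and assume only that $P$ has an open orbit $\OO$ in $X$. Fix a reduced expression $s_m\cdots s_1$ of the longest element of the relative Weyl group. Let $P_i\supset P$ be the parabolic $k$-subgroup attached to the simple reflection $s_i$.

\begin{theorem}\label{thm:chain}
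Two points $x,x'\in\OO(k)$ lie in the same $G(k)$-orbit if and only if there are points $x=x_0,x_1,\dots,x_m=x'$ of $\OO(k)$ with $x_i\in P_i(k)x_{i-1}$ for all $i$.
\end{theorem}

\begin{proof}
Let $n_i\in P_i(k)$ represent $s_i$, and let $V_i\subset P$ be the unipotent group attached to the positive multiples of the corresponding relative root. By the relative Bruhat decomposition \cite[\S21]{Borel}, $Pn_iV_i$ is dense in $P_i$, and
$$
P\times V_m\times\dots\times V_1\longrightarrow G,\qquad(p,v_m,\dots,v_1)\longmapsto p\,n_mv_m\cdots n_1v_1
$$
is an open immersion over $k$. For $y\in\OO$, the set of $g\in P_i$ with $gy\in\OO$ is open, nonempty and stable under $P$ on the left, so it meets $n_iV_i$. By induction, the conditions
$$
n_iv_i\cdots n_1v_1x\in\OO\qquad(i=1,\dots,m)
$$
define a nonempty open subset $\Omega\subseteq G$.

Suppose $x'=g_0x$ with $g_0\in G(k)$, and let $H$ be the identity component of the stabilizer of $x$. Since $x'\in\OO$, the set $Pg_0H$ is dense in $G$, and hence so is $P(k)g_0H(k)$. The latter set therefore meets $\Omega$. As $P\Omega=\Omega$, there is $g\in\Omega(k)$ with $gx=x'$. The factors of $g$ are rational and give the required chain. The converse is clear.
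\end{proof}

\section{The relations attached to the colors}\label{sec:main}

\subsection{Equations of the colors}

The algebra $\kb[\Gs]$ is factorial and its units are constant. For $x\in\OO$ and $D\in\DD$, let $F_D=F_{D,x}\in\kb[\Gs]$ be the equation of the pullback of $D$ under $g\mapsto gx$, normalized by $F_D(1)=1$. There is a weight $\omega_D$ such that $F_D(bg)=\omega_D(b)^{-1}F_D(g)$ for $b\in B_S$. By uniqueness,
\begin{equation}\label{eq:change}
F_{D,ux}(g)=F_{D,x}(gu),\qquad F_{D,tx}(g)=F_{D,x}(t^{-1}gt)\qquad(u\in U,\ t\in T),
\end{equation}
and $\sigma F_D=F_{\sigma D}$ for $\sigma\in\Gamma$ if $x$ is rational.

For $J\subseteq S$, the group $P_J$ maps onto the adjoint group of $G_J$. Take the image of the stabilizer $(P_J)_x$ there, and let $Q=Q_{J,x}$ be its preimage in $G_J$.

\begin{lemma}\label{lem:eq}
\begin{enumerate}
\item If $g\in\Gs$ and $gx\in\OO$, then $\pi(gx)=\prod_{D\in\DD}\rho_D(F_D(g))^{-1}\cdot\pi(x)$.
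\item We have $\{g\in G_J\mid gx\in\OO\}=B_JQ$. The $Q$-orbits in the set of components of $G_J\setminus B_JQ$ correspond to the colors $D\in\DD_J$, and their reduced equations are the restrictions of the $F_D$. The other $F_D$ restrict to $1$.
\item Up to scalars, the rational (resp.\ regular) $B_J\times Q$-eigenfunctions on $G_J$ are the Laurent (resp.\ ordinary) monomials in the $F_D$, $D\in\DD_J$.
\item The number $\langle\alpha^\vee,\omega_D\rangle$ is $0$ if $\alpha$ does not move $D$. Otherwise it is $2$ in type \textup{(N)} and $1$ in types \textup{(U)} and \textup{(T)}.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $f_\chi(gx)/f_\chi(x)$ and $\prod_DF_D(g)^{\langle\rho_D,\chi\rangle}$ have the same divisor and agree at $1$. This gives (1).

The open set $P_Jx$ meets exactly the colors in $\DD_J$. The map $B\times G_J\to P_Jx$, $(b,g)\mapsto bgx$, is smooth and surjective, so it preserves codimensions and reducedness under pullback. The kernel of the map from $P_J$ to the adjoint group of $G_J$ lies in $B$. Hence the $B$-orbits in $P_Jx$, which are finite in number, correspond to the double cosets in $B_J\backslash G_J/Q$. This gives (2).

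The divisor of an eigenfunction is $Q$-stable and misses $B_JQ$, whence (3). Finally, (2) for $J=\{\alpha\}$ shows that $\langle\alpha^\vee,\omega_D\rangle$ is the number of points of $B\backslash P_\alpha$ corresponding to $D$.
\end{proof}

Suppose that all components of $J$ have type $\mathsf A_{n-1}$, with $n=2$ or $3$. This holds whenever $J$ is a $\Gamma$-orbit. For $\alpha\in J$, use the pinning to identify the factor of $G_J$ containing $\alpha$ with $SL_n$, in such a way that $\alpha$ is the first simple root. Let $g_\alpha\in SL_n$ be the corresponding component of $g\in G_J$, and put
$$
w^\alpha(g)=\text{the first column of }g_\alpha^{-1}.
$$
The functions of left weight $\omega_\alpha$ on $G_J$ are the linear forms in $w^\alpha$. Those of weight $2\omega_\alpha$ are the quadratic forms in $w^\alpha$. If $\alpha$ and $\alpha'$ lie in distinct factors, those of weight $\omega_\alpha+\omega_{\alpha'}$ are the bilinear forms in $w^\alpha,w^{\alpha'}$.

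\subsection{Statement of the theorem}

We call a color $D$ \emph{special} in the following two cases:
\begin{itemize}
\item $D$ is moved by a root $\alpha$ of type (N), in which case we put $\alpha'=\alpha$;
\item $D$ is moved by two distinct $\Gamma$-conjugate roots $\alpha,\alpha'$ of type (U).
\end{itemize}
All other colors are \emph{free}. By Proposition~\ref{prop:luna}, the special colors can be read off from $\Sigma_X$ and the action of $\Gamma$ on $S$.

For a special color, the restriction of $F_{D,x}$ to $G_{\{\alpha,\alpha'\}}$ equals $(w^\alpha)^\top M w^{\alpha'}$. Here $M$ is a $2\times2$ matrix with $M_{11}=1$, taken symmetric if $\alpha=\alpha'$. Put $\delta_D(x)=-\det M$.

\begin{lemma}\label{lem:delta}
The function $\delta_D$ descends to a nowhere vanishing function on $Z$, defined over $k_D$. It satisfies $\delta_D(tz)=\alpha(t)\alpha'(t)\,\delta_D(z)$ for $t\in T$.
\end{lemma}

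\begin{proof}
If $M$ were singular, the restriction of $F_D$ would be a square or a product of linear forms on two different factors. Both contradict Lemma~\ref{lem:eq}(2). The remaining claims follow from \eqref{eq:change}. Indeed, the unipotent radical of $P_{\{\alpha,\alpha'\}}$ does not affect the restriction, the group $U_{\{\alpha,\alpha'\}}$ acts by unimodular changes of variables, and $t$ multiplies $w_2^\alpha$ by $\alpha(t)$ and fixes $w_1^\alpha$. The construction commutes with $\Gamma$.
\end{proof}

Thus $\delta_D$ is determined by its value at one point.

Let $D$ be special and $I=\Gamma\alpha$. Every $\beta\in I$ moves a single color, which is special. So $\beta\mapsto\beta'$ is a $\Gamma$-equivariant permutation of $I$. It induces an automorphism $w\mapsto w'$ of $k_\alpha$ with fixed field $k_D$. We call $D$ \emph{binary} or \emph{ternary} according as the components of $I$ have type $\mathsf A_1$ or $\mathsf A_2$. In the ternary case, let $\beta^*$ be the neighbor of $\beta$ in $I$. This induces a second automorphism $w\mapsto w^*$ of $k_\alpha$.

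For $z\in Z(k)$ we now define a set $C_D(z)$, writing $\delta=\delta_D(z)$ if $D$ is special.
\begin{itemize}
\item If $D$ is free, then $C_D(z)=k_D^\times$.
\item If $D$ is binary, then $C_D(z)$ consists of the nonzero elements
$$
w_1w_1'-\delta\,w_2w_2',\qquad w_i\in k_\alpha.
$$
\item If $D$ is ternary, then $C_D(z)$ consists of the nonzero elements
$$
w_1w_1'-\delta\,w_2w_2'+\delta\delta^*\,w_3w_3',\qquad w_i\in k_\alpha,\quad w_1w_3^*+w_1^*w_3=w_2w_2^*.
$$
\end{itemize}
In the binary case, these are the norms from $k_D[\sqrt\delta]$ if $\alpha=\alpha'$, and the reduced norms of the quaternion algebra $(k_\alpha/k_D,\delta)$ otherwise. Ternary colors occur only if $G$ has a factor of outer type $\mathsf A_{2l}$.

\begin{theorem}\label{thm:main}
Let $G$ be quasi-split and let $X$ be a spherical homogeneous $G$-variety. Then $X(k)/G(k)$ is the quotient of $Z(k)$ by the equivalence relation generated by
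$$
z\sim tz\quad(t\in T(k))\qquad\text{and}\qquad z\sim\nu_D(c)z\quad(D\in\DD,\ c\in C_D(z)).
$$
\end{theorem}

\begin{corollary}\label{cor:abelian}
If $X$ has no special colors, then $X(k)/G(k)$ is a torsor under the abelian group $A(k)\big/\,T(k)\prod_D\nu_D(k_D^\times)$.
\end{corollary}

\begin{corollary}\label{cor:subgroups}
A $G(\kb)$-conjugacy class of spherical subgroups contains a $k$-subgroup $H$ if and only if its combinatorial invariants are $\Gamma$-stable. In that case, the $G(k)$-conjugacy classes of $k$-subgroups in it are the classes given by Theorem~\ref{thm:main} for $X=G/N_G(H)$.
\end{corollary}

\begin{proof}
The first assertion is the theorem of Borovoi and Gagliardi for quasi-split groups \cite[\S1]{BG}. For the second, the $k$-points of $G/N_G(H)$ are the conjugates of $H$ defined over $k$.
\end{proof}

The theorem rests on the following computation, carried out in the next two subsections.

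\begin{proposition}\label{prop:values}
Let $I\subseteq S$ be a $\Gamma$-orbit, $x\in\OO(k)$ and $z=\pi(x)$. The families $(F_D(g))_{D\in\DD_I}$, for $g\in G_I(k)$ with $gx\in\OO$, are exactly the $\Gamma$-equivariant families $(c_D)$ with $c_D\in C_D(z)$. In particular, $C_D(z)\subseteq k_D^\times$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $G$ is a torus, there is nothing to prove. Otherwise we apply Theorem~\ref{thm:chain}, where the parabolic subgroups are the $P_I$ for the $\Gamma$-orbits $I\subseteq S$. Since $B\backslash P_I=B_I\backslash G_I$, we have $P_I(k)x=B(k)G_I(k)x$. By Lemma~\ref{lem:eq}(1) and Proposition~\ref{prop:values}, the image of $G_I(k)x\cap\OO$ in $Z(k)$ consists of the points
$$
\prod_{D\in\DD_I/\Gamma}\nu_D(c_D)^{-1}\cdot z,\qquad c_D\in C_D(z).
$$
If this product has several factors, then all the colors in it are free and the factors can be applied one at a time. Finally, $C_D(z)$ is stable under inversion: if $w$ gives the value $c$, then $w/c$ gives $c^{-1}$.
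\end{proof}

\subsection{Special colors}\label{subsec:special}

We prove Proposition~\ref{prop:values} when $\DD_I$ contains a special color $D$. Then $\DD_I$ is the $\Gamma$-orbit of $D$, so it suffices to find the values of $F_D$. On $G_I$ we have $F_D=(w^\alpha)^\top M_Dw^{\alpha'}$. The matrix $M_D$ has size $n\in\{2,3\}$, is symmetric if $\alpha=\alpha'$, and its first two leading minors are $1$ and $-\delta$.

Suppose $n=3$. Let $v$ and $v'$ be the last rows of $g_\alpha$ and $g_{\alpha'}$. Applying the pinned outer automorphism of $SL_3$ gives
\begin{equation}\label{eq:dual}
w^{\alpha^*}=(v_3,-v_2,v_1)^\top.
\end{equation}
The function $v'\adj(M_D)v^\top$ is a $B_I\times Q$-eigenfunction, because $F_D$ is one. Its weight is $\omega_{\alpha^*}+\omega_{(\alpha')^*}$ and its value at $1$ is $-\delta$. The weight of each color in $\DD_I$ is a sum of two fundamental weights. So by Lemma~\ref{lem:eq}(3),
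\begin{equation}\label{eq:adj}
v'\adj(M_D)v^\top=-\delta\,F_{D^*},
\end{equation}
where $D^*$ is the color moved by $\alpha^*$. In particular, $(\alpha')^*=(\alpha^*)'$. If $M_D=\diag(1,-\delta,\mu)$, then \eqref{eq:dual} and \eqref{eq:adj} give $M_{D^*}=\diag(1,-\mu/\delta,\mu)$. Hence $\mu=\delta\,\delta_{D^*}(z)=\delta\delta^*$.

Now let $n=2$ or $3$. By \eqref{eq:change}, replacing $x$ with $ux$ for $u\in U_I$ changes $M_D$ into $(u_\alpha^{-1})^\top M_Du_{\alpha'}^{-1}$. By Gaussian elimination, there are unique $u_\alpha,u_{\alpha'}$ making this matrix diagonal. For $n=3$ we have just seen that they also make $M_{D^*}$ diagonal. So there is a unique $u\in U_I$ making the matrices of all colors in $\DD_I$ diagonal. Being unique, $u$ is rational. Replacing $x$ with $ux$ affects neither $z$ nor the set of values. We may therefore assume
$$
M_D=\diag(1,-\delta)\qquad\text{or}\qquad M_D=\diag(1,-\delta,\delta\delta^*).
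$$

The map $g\mapsto(w^\beta(g))_{\beta\in I}$ identifies $U_I\backslash G_I$ with the variety of families of nonzero vectors, subject for $n=3$ to the equation $vw^\alpha=0$ in each factor. Rational points of $U_I\backslash G_I$ lift to $G_I(k)$. Hence $w^\alpha(g)$, for $g\in G_I(k)$, runs over all nonzero $w\in k_\alpha^n$, subject for $n=3$ to $w_3^*w_1-w_2^*w_2+w_1^*w_3=0$. Moreover $w^{\alpha'}(g)=w'$. The nonzero values of $F_D$ thus form the set $C_D(z)$. \qed

\subsection{Free colors}\label{subsec:free}

Suppose now that all colors in $\DD_I$ are free. Let $R$ be the $k$-torus $(\kb^\times)^{\DD_I}$, and let $F=(F_D):B_IQ\to R$. We must show that $F$ is surjective on $k$-points.

\emph{This holds if $H^1(k,Q^\flat)=1$.} Indeed, $F$ factors through $Y=B_IQ/Q^\flat$, and $U_I\backslash Y$ is homogeneous under the diagonalizable group $T_I\times Q/Q^\flat$. Its points are separated by eigenfunctions, hence by $F$. The image of $F$ is a closed subgroup of $R$. It is all of $R$, because no nontrivial monomial in the $F_D$ is constant. So the fiber of $Y\to R$ over a $k$-point is a $U_I$-orbit. It has a $k$-point, which lifts to $G_I(k)$.

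Over $\kb$ we have $G_I=(SL_n)^r$. Let $Q_1,\dots,Q_r$ be the projections of $Q$ to the factors; they are permuted transitively by $\Gamma$. Since $Q$ has an open orbit on $B_I\backslash G_I$,
\begin{equation}\label{eq:dim}
\dim Q\ge rn(n-1)/2,\qquad\dim Q_j\ge n(n-1)/2.
\end{equation}
There are four cases.

\subsubsection*{Case 1: $Q_j$ lies in a Borel subgroup}
Then $Q^\flat$ is unipotent, so $H^1(k,Q^\flat)=1$.

\subsubsection*{Case 2: $Q_j=SL_n$}
The Lie algebra of $Q$ is a subdirect product of simple algebras. So the factors are partitioned into blocks, and $Q^\circ$ is a product of twisted diagonal copies of $SL_n$, one in each block. The group $Q$ is generated by $Q^\circ$ and the center of $G_I$, and $Q^\flat=Q^\circ$. All blocks have the same size $m$. By \eqref{eq:dim}, $m\le3$ if $n=2$ and $m\le2$ if $n=3$.

If $m=1$, there are no colors. If $m=2$, the double cosets in each block correspond to the Bruhat cells of $SL_n$. Each root of $I$ then has type (U) and shares its color with a root of the other factor. Such colors are special, contrary to our assumption. If $m=3$, let $k'$ be the field of definition of a block. Then $Q^\circ$ is the Weil restriction of a $k'$-form of $SL_2$. This form splits over the field of definition of one factor, which is cubic over $k'$. A quaternion algebra split by a cubic extension is split, so $H^1(k,Q^\flat)=1$.

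\subsubsection*{Case 3: $Q_j$ is a proper irreducible subgroup}
Then $Q_j$ is reductive, and \eqref{eq:dim} forces $Q_j^\circ$ to be conjugate to $SO_n$. So $Q_j$ has a semi-invariant quadratic form and no semi-invariant linear form. By Lemma~\ref{lem:eq}(3), some color has weight $2\omega_\alpha$ on $G_I$. Then $\alpha$ has type (N), contrary to our assumption.

\subsubsection*{Case 4: $n=3$, and $Q_j$ is reducible but lies in no Borel subgroup}
Some element of $\Gamma$ exchanges the two simple roots of the $j$-th factor. It preserves $Q_j$ and exchanges the two classes of maximal parabolic subgroups. Hence $Q_j$ stabilizes both a line and a plane. These are complementary and the plane is irreducible. By \eqref{eq:dim}, $SL_2\subseteq Q_j\subseteq GL_2$ in a suitable basis.

The projection of $\operatorname{Lie}Q$ to $(\mathfrak{sl}_2)^r$ is a product of $r/m$ twisted diagonals for some $m$. Thus $3r\le\dim Q\le 3r/m+r$, so $m=1$ and $Q\supseteq(SL_2)^r$. The group $SL_2$ is transitive on the flags in general position with respect to the line and the plane. Hence the $F_D$ are linear forms in the $w^\alpha$, one for each $\alpha\in I$. Their weights are the fundamental weights, so $F$ restricts to an isomorphism $T_I\to R$.

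This completes the proof of Proposition~\ref{prop:values}. \qed

\section{Weyl group action: the split case}\label{sec:split}

In this section $G$ is split, so that $\Gamma$ acts trivially on $S$ and on $\Lambda$. We write $(a,b)\in\Br(k)$ for the class of a quaternion algebra.

\subsection{A finite model}

Lemma~\ref{lem:eq}(1) gives $\alpha^\vee|_\Xi=\sum_D\langle\alpha^\vee,\omega_D\rangle\rho_D$. In particular, the relations from roots of type (U) already come from $T(k)$.

Call $\alpha$ \emph{inert} if it has type (N), or if it has type (T) and its two colors are $\Gamma$-conjugate. The colors moved by an inert root have $\rho_D=\rho_\alpha:=\frac12\alpha^\vee|_\Xi$. In type (N), put $\delta_\alpha=\delta_D$. In type (T), define $\delta_\alpha$ in the same way from the product of the equations of the two colors; then $k_D=k(\sqrt{\delta_\alpha(z)})$ for all $z\in Z(k)$. In both types $\delta_\alpha$ transforms by the character $2\alpha\in\Xi$, and the relation of Theorem~\ref{thm:main} reads
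\begin{equation}\label{eq:move}
z\sim\rho_\alpha(c)z\qquad\text{for }c\in k^\times\text{ with }(c,\delta_\alpha(z))=0.
\end{equation}

Let $\Lambda_0$ be the smallest sublattice of $\Lambda$ which
\begin{itemize}
\item contains the image of the cocharacter lattice of $T$,
\item contains $\rho_D$ for every $\Gamma$-fixed color $D$ moved by a root of type (T), and
\item contains $\rho_\alpha$ whenever $\alpha$ is inert and $2\alpha$ takes an odd value on $\Lambda_0$.
\end{itemize}
The group $\Phi=\Lambda/\Lambda_0$ is finite. Let $E$ be the set of inert roots $\alpha$ such that $2\alpha$ is even on $\Lambda_0$. Let $\Z(k)$ be the quotient of $Z(k)$ by the translations $\lambda(c)$, $\lambda\in\Lambda_0$, $c\in k^\times$. It is a torsor under $\Phi\otimes k^\times$. For $\alpha\in E$, the square class of $\delta_\alpha$ is well defined on $\Z(k)$.

\begin{proposition}\label{prop:split}
The set $X(k)/G(k)$ is the quotient of $\Z(k)$ by the relations \eqref{eq:move} with $\alpha\in E$.
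\end{proposition}

\begin{proof}
Let $\Lambda_1$ be the group of those $\lambda\in\Lambda$ for which $\lambda(c)z\sim z$ for all $c$ and $z$. By Theorem~\ref{thm:main}, it has the first two properties listed above. Let $\alpha$ be inert and let $\lambda\in\Lambda_1$ with $\langle\lambda,2\alpha\rangle$ odd. Given $z$, choose $s\in k^\times$ such that $\delta_\alpha(\lambda(s)z)$ is a square. Then, for every $c$,
$$
z\sim\lambda(s)z\sim\rho_\alpha(c)\lambda(s)z\sim\rho_\alpha(c)z.
$$
So $\rho_\alpha\in\Lambda_1$, and therefore $\Lambda_0\subseteq\Lambda_1$. Conversely, all relations of Theorem~\ref{thm:main} other than those for $\alpha\in E$ are trivial on $\Z(k)$.
\end{proof}

Let $W_E$ be the Weyl group of $E$. It is a subgroup of the very little Weyl group of \cite{CFT2}. The formulas
$$
s_\alpha z=\rho_\alpha(-\delta_\alpha(z))^{-1}z\qquad(\alpha\in E)
$$
define an action of $W_E$ on $Z$ over $k$. To see this, take as origin a $\kb$-point where all $\delta_\alpha$ equal $-1$; the formulas then give the action on $A$ dual to the usual one on $\Xi$. This action preserves $\Lambda_0$, so it descends to $\Z(k)$. Since $(-\delta,\delta)=0$, we have $s_\alpha z\sim z$.

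\begin{corollary}\label{cor:real}
For $k=\RR$, the $G(\RR)$-orbits on $X(\RR)$ correspond bijectively to the $W_E$-orbits on $\Z(\RR)$.
\end{corollary}

\begin{proof}
A relation \eqref{eq:move} can be nontrivial only if $c<0<\delta_\alpha(z)$, and then it is $z\sim s_\alpha z$.
\end{proof}

Thus the failure of the braid relations found in \cite[\S7.5]{CFT2} disappears once the translations by $\Lambda_0$ are divided out.

\subsection{Cohomological invariants}

Assume that all colors are defined over $k$. Then $\Lambda_0$ and $E$ do not change under field extension. Every $\alpha\in E$ has type (N), so $2\alpha$ is primitive in $\Xi$. We regard $\Z$ and
$$
X/G:\ K\longmapsto X(K)/G(K)
$$
as functors on the field extensions of $k$. For such a functor $\mathcal F$, let $\Inv(\mathcal F)$ be the ring of natural transformations from $\mathcal F$ to $K\mapsto H^*(K,\ZZ/2)$.

Over a general field, the classes in $\Z(k)$ are much larger than the $W_E$-orbits. Nevertheless they have the same invariants. For quadratic forms, this amounts to Serre's theorem that all invariants are combinations of Stiefel--Whitney classes \cite[\S17]{GMS}.

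\begin{theorem}\label{thm:inv}
Restriction is an isomorphism $\Inv(X/G)\simeq\Inv(\Z)^{W_E}$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:split}, it suffices to show that any $a\in\Inv(\Z)^{W_E}$ respects \eqref{eq:move}. Fix $z\in Z(K)$ and $\alpha\in E$, put $\delta=\delta_\alpha(z)$, and choose $\lambda\in\Lambda$ with $\langle\lambda,2\alpha\rangle=1$.

For $s,c$ in extensions of $K$, the class $a(\lambda(s)\rho_\alpha(c)z)$ is an invariant of torsors under a product of two groups of roots of unity. It is therefore determined by its generic value, which is unramified on $\mathbb G_m^2$ \cite[\S\S9--12]{GMS}. Consequently
$$
a(\lambda(s)\rho_\alpha(c)z)=a_0+(s)a_1+(c)\bigl(b_0+(s)b_1\bigr)
$$
with $a_i,b_i\in H^*(K,\ZZ/2)$. Invariance under $s_\alpha$ at the point $\lambda(s)z$ gives
$$
0=(-s\delta)\bigl(b_0+(s)b_1\bigr)=(-\delta)b_0+(s)\bigl(b_0+(\delta)b_1\bigr).
$$
Taking the residue at $s=0$ yields $b_0=(\delta)b_1$. Hence $a(\rho_\alpha(c)z)-a(z)=(c)(\delta)b_1$, which vanishes if $(c,\delta)=0$.
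\end{proof}

The essential dimension of $X/G$ is the least $d$ such that every orbit, over every extension of $k$, contains a point defined over a subfield of transcendence degree at most $d$. The next result extends Reichstein's computation for quadratic forms \cite{Rei}. The use of valuations for the lower bound is standard.

\begin{theorem}\label{thm:ed}
If $k$ is algebraically closed, the essential dimension of $X/G$ is the minimal number $d$ of generators of $\Phi$. In particular, $G(K)$ is transitive on $X(K)$ for all $K\supseteq k$ if and only if $\Phi=0$.
\end{theorem}

\begin{proof}
A point of $Z(k)$ identifies $\Z(K)$ with $\Phi\otimes K^\times$. This gives the upper bound.

Choose a prime $p$ with $\dim_{\FF_p}\Phi/p\Phi=d$. Let $K=k(t_1,\dots,t_d)$, with the lexicographic valuation $v:K^\times\to\ZZ^d$. Each $z\in\Z(K)$ gives a tensor $v(z)\in\Phi/p\Phi\otimes\FF_p^d$. Call $z$ \emph{nondegenerate} if this tensor has rank $d$. Such $z$ exist, and we claim that \eqref{eq:move} preserves nondegeneracy.

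For odd $p$ this is clear, since $2\rho_\alpha\in\Lambda_0$. For $p=2$, the character $2\alpha$ induces a nonzero linear form on $\Phi/2\Phi$. So $v(\delta_\alpha(z))$ is nonzero modulo $2$ when $z$ is nondegenerate. The valuation of a norm from $K(\sqrt{\delta_\alpha(z)})$ is then congruent to $0$ or to $v(\delta_\alpha(z))$. Thus $v(z)$ is either unchanged or replaced by $s_\alpha v(z)$, which proves the claim.

Suppose that the orbit of a nondegenerate $z$ has a point over a subfield $K_0\supseteq k$. It then has one in $\OO(K_0)$. By the claim, $v(K_0^\times)$ maps onto $\FF_p^d$. Hence $K_0$ has transcendence degree at least $d$.
\end{proof}

\section{Local and global fields}\label{sec:arith}

\subsection{Hasse invariants}

We keep the notation of Section~\ref{sec:split}, with no assumption on the colors. The group $V=(k^\times/k^{\times2})^E$ acts on $\Z(k)$ through $\rho(t)=\prod_{\alpha\in E}\rho_\alpha(t_\alpha)$, and
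\begin{equation}\label{eq:delta}
\delta_\alpha(\rho(t)z)=\delta_\alpha(z)\prod_{\beta\in E}t_\beta^{\langle\beta^\vee,\alpha\rangle}.
\end{equation}
The image of $z$ in $\Z(k)/V$ depends only on its orbit. We call it the \emph{discriminant}.

Fix $z$. A \emph{move} at $\alpha$ multiplies the coordinate $t_\alpha$ of $t\in V$ by some $c$ with $(c,\delta_\alpha(\rho(t)z))=0$. Moves are reversible. Call $t$ \emph{reachable} if it is obtained from $1$ by moves. By Proposition~\ref{prop:split}, $z'\sim z$ if and only if $z'=\rho(t)z$ for some reachable $t$. The same definition makes sense over a real completion of $k$, where reachability is a condition on the finite set of sign vectors.

For a connected component $C$ of $E$, let $C_l$ be its set of long roots, with the convention that $C_l=C$ in the simply laced case and in type $\mathsf G_2$. Define the \emph{Hasse invariant}
$$
h_C(z,t)=\sum_{\alpha\in C_l}(\delta_\alpha(z),t_\alpha)+\sum_{\{\alpha,\beta\}\subseteq C_l\text{ adjacent}}(t_\alpha,t_\beta)\ \in\Br(k).
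$$
For $\alpha\in C_l$, the exponent in \eqref{eq:delta} is odd exactly when $\beta$ is a neighbor of $\alpha$ in $C_l$. Therefore
\begin{equation}\label{eq:cocycle}
h_C(z,tt')=h_C(z,t)+h_C(\rho(t)z,t').
\end{equation}
In particular, $h_C(z,t)$ is unchanged by moves, over any field.

\begin{theorem}\label{thm:hasse}
Let $G$ be split over a $p$-adic field or a number field $k$. Two elements $z,z'\in\Z(k)$ define the same $G(k)$-orbit if and only if $z'=\rho(t)z$ for some $t\in V$ such that $h_C(z,t)=0$ for all $C$ and $t$ is reachable over every real completion of $k$.
\end{theorem}

\begin{proof}
The conditions are necessary, and we show that they make $t$ reachable. We may assume that $E=C$ is connected. By \emph{positive} we mean nonzero and positive at all real places.

If $\delta>0$ at a real place $v$, then some value of $x^2-\delta y^2$ is negative at $v$ and positive at the other real places. So moves over the real completions can be imitated over $k$, one place at a time. We may thus assume that all $t_\alpha$ are positive.

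Let $J\subseteq C$ be a connected subdiagram outside which $t_\alpha=1$, and let $\beta_1$ be an end vertex of $J$. In two situations we make $t_{\beta_1}=1$ by moves in $J$, keeping $t$ positive. Write $d_i=\delta_{\beta_i}(\rho(t)z)$. We use two facts. A nondegenerate quaternary form $\langle1,\dots\rangle$ over $k$ represents every positive element \cite[Ch.~VI]{Lam}. The resulting affine quadric is rational, so its $k$-points are Zariski dense and satisfy weak approximation.

(a) Suppose $J$ contains a path $\beta_1,\beta_2,\beta_3$ with $\langle\beta_2^\vee,\beta_1\rangle$ and $\langle\beta_3^\vee,\beta_2\rangle$ odd. We may move successively at $\beta_3,\beta_2,\beta_1$ with any nonzero multipliers
$$
c_3=x_2^2-d_3x_3^2,\qquad c_2=x_1^2-d_2c_3,\qquad c_1=x_0^2-d_1c_2.
$$
Here $c_1$ is a quaternary form in the $x_i$, so $c_1=t_{\beta_1}$ is solvable. At a real place there are solutions with $c_2,c_3>0$: take $1\gg x_1\gg x_2\gg x_3>0$. Hence there is a solution over $k$ with $c_2,c_3$ positive.

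(b) Suppose $\beta_1$ is short and joined by a double edge to $\beta_2\in J$. Let $N$ be the norm of $k[\sqrt{d_1}]$. Solve $N(\xi)+d_1d_2N(\eta)=t_{\beta_1}$ with $N(\eta)\ne0$, and write $\xi/\eta=x_0+x_1\sqrt{d_1}$. Move successively at $\beta_1,\beta_2,\beta_1$ with the multipliers
$$
N(\eta),\qquad c_2=x_1^2-d_2,\qquad c_1=x_0^2-d_1c_2.
$$
This is allowed because $\langle\beta_1^\vee,\beta_2\rangle=-2$ and $\langle\beta_2^\vee,\beta_1\rangle=-1$. We have $N(\eta)c_1=t_{\beta_1}$. At a real place there are solutions with $x_0\gg x_1\gg1$, so we can arrange that $c_2$ is positive.

Start with $J=C$. Using (a) and (b), remove the roots outside $C_l$ one at a time, beginning at the short end of the diagram. Then use (a) until $J\subseteq C_l$ has at most two elements.

If $J=\{\beta_1,\beta_2\}$, the equation $h_C(z,t)=0$ says that $(d_1,d_2)=(d_1t_{\beta_2},d_2t_{\beta_1})$. So $d_2t_{\beta_1}$ is the square of a pure quaternion in $(d_1,d_2)$. Equivalently,
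$$
t_{\beta_1}=x_0^2-d_1(x_1^2-d_2x_2^2)
$$
is solvable. By density we may take $x_1^2-d_2x_2^2\ne0$. Moves at $\beta_2$ and $\beta_1$ then make $t_{\beta_1}=1$. Finally, if $J=\{\beta\}$, then $h_C(z,t)=(\delta_\beta(z),t_\beta)=0$ and one move gives $t=1$. These last two steps do not use positivity.
\end{proof}

\begin{corollary}\label{cor:padic}
Let $k$ be $p$-adic, $V_0=\Ker(V\to\Phi\otimes k^\times)$ and $h=(h_C)_C$. The orbits with the same discriminant as $z$ are parameterized by the group $h(z,V)/h(z,V_0)$. The group $h(z,V)$ has one factor $\ZZ/2$ for each component $C$ of $E$, except for those with $C_l=\{\alpha\}$ and $\delta_\alpha(z)$ a square.
\end{corollary}

\begin{proof}
By \eqref{eq:cocycle}, $h(z,t_0t)=h(z,t_0)+h(z,t)$ for $t_0\in V_0$. By \eqref{eq:cocycle} and the theorem, $\rho(t)z\sim\rho(t')z$ if and only if $h(z,t)=h(z,t_0t')$ for some $t_0\in V_0$. The last assertion follows from the nondegeneracy of the Hilbert symbol.
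\end{proof}

\subsection{Arbitrary forms of $G$}\label{subsec:forms}

Now let $G$ be arbitrary and $X$ spherical over $\kb$. Choose $B$ over $\kb$. An element $\sigma\in\Gamma$ acts on the characters of $B$, on $\Xi$ and on $\DD$: apply $\sigma$, then an element of $G$ taking $\sigma B$ back to $B$. This defines the $k$-tori $T$ and $A$, the fields $k_D$ and the maps $\nu_D$, although $T$ need not embed in $G$ over $k$.

\begin{theorem}\label{thm:forms}
Let $k$ be a $p$-adic field or a totally imaginary number field, and assume that $X$ has no roots of type \textup{(N)}. Then a base point in $X(k)$ yields a bijection
$$
X(k)/G(k)\simeq A(k)\Big/\,T(k)\prod_D\nu_D(k_D^\times).
$$
\end{theorem}

\begin{proof}
Replacing $G$ by a central extension with quasi-trivial torus as kernel changes neither side. So we may assume $[G,G]=\Gs$. Then $\kb[G]$ is factorial, and its units are the multiples of characters. Let $H$ be the stabilizer of the base point, which we may assume to lie in $\OO$. Put $M=H/H^\flat$ and $R=(\kb^\times)^{\DD}$.

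As in the study of Cox rings \cite{Brion}, consider the lattice of rational $B\times H$-eigenfunctions on $G$ modulo scalars. Such a function is determined by its $B$-weight $\chi$ and its divisor $\sum n_DD$. These are subject only to $\chi|_{T_S}=\sum n_D\omega_D$. So this lattice is the character group of the $k$-torus $T'=(T\times R)/T_S$. Every character of $H$ occurs, since every homogeneous line bundle on $X$ has a rational $B$-eigensection. We obtain exact sequences over $k$:
\begin{equation}\label{eq:tori}
1\to M\to T'\to A\to1,\qquad 1\to R\to T'\to G/\Gs\to1.
\end{equation}
The tori $R$ and $T_S$ are quasi-trivial. In particular, $T(K)\times R(K)\to T'(K)$ is onto for all $K\supseteq k$.

\emph{We claim that $H^\flat$ is connected, with simply connected semisimple Levi subgroup.} We work over $\kb$. The preimage of a color $D$ in $G$ is irreducible. Otherwise its components, being permuted by $H$, would have equal weights, and $\omega_D$ would be divisible by their number. By Lemma~\ref{lem:eq}(4), this requires type (N).

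It follows that $\widehat X=G/H^\flat$ is a spherical $G\times M^\circ$-variety with $T'$ in the role of $A$. Its colors are principal divisors indexed by $\DD$, and their cocharacters are the basic ones of $R$. It has no roots of type (N), so its colors are free over any field $K\supseteq\kb$. By Proposition~\ref{prop:values} and Lemma~\ref{lem:eq}(1), the translations by $R(K)$ are realized by $\Gs(K)$. Hence $G(K)$ is transitive on $\widehat X(K)$.

Taking $K=\kb(\widehat X)$, we get a rational section of $G\to\widehat X$. So an open subset of $G$ is the product of $H^\flat$ and a variety. Thus $H^\flat$ is connected and $\Pic H^\flat=0$. Also $\Pic\widehat X=0$, since it is generated by the colors. So every character of $H^\flat$ extends to $G$ and is therefore trivial. The claim follows.

By the theorems of Kneser, Harder and Chernousov \cite[Thms.~6.4, 6.6]{PR}, $H^1(k,\cdot)$ vanishes on all forms of $H^\flat$ and of $\Gs$. By those of Douai and Borovoi \cite[\S\S5--6]{Bv}, every nonabelian $H^2$-class over $k$ with coefficients in a connected group without characters is neutral. Hence $H^1(k,H)\to H^1(k,M)$ is bijective and $H^1(k,G)\to H^1(k,G/\Gs)$ is injective. With \eqref{eq:tori} and $H^1(k,R)=1$, we conclude that
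\begin{align*}
X(k)/G(k)&\simeq\Ker\bigl(H^1(k,M)\to H^1(k,G/\Gs)\bigr)\\
&=\Ker\bigl(H^1(k,M)\to H^1(k,T')\bigr)\simeq A(k)/T'(k).\qedhere
\end{align*}
\end{proof}

\begin{question}
How does the Tits class of $G$ enter the Hasse invariants when $G$ is not quasi-split and $X$ has roots of type (N)?
\end{question}

\section{Examples}\label{sec:ex}

\subsection{Quadratic forms}

For $X=GL_n/O_n$, the variety $Z$ consists of the diagonal forms $\langle a_1,\dots,a_n\rangle$. We have $E=S$, $\Phi=(\ZZ/2)^n$ and $\delta_{\alpha_i}=-a_{i+1}/a_i$. The relation \eqref{eq:move} multiplies the square classes of $a_i$ and $a_{i+1}$ by a value of $\langle1,a_ia_{i+1}\rangle$. This is Witt's theorem. Corollary~\ref{cor:real} is the law of inertia. Theorem~\ref{thm:hasse} is the classification of forms by discriminant, Hasse invariant and signatures. The exception in Corollary~\ref{cor:padic} is the hyperbolic plane.

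\subsection{Labelings of Dynkin diagrams}\label{ex:dynkin}

Let $G$ be split and adjoint, and let $X$ be the conjugacy class of a Chevalley involution. All simple roots have type (N), and the $2\alpha$ form a basis of $\Xi$. So the functions $\delta_\alpha$ identify $\Z(k)$ with the set of labelings of the Dynkin diagram by square classes. Two involutions are $G(k)$-conjugate if and only if their labelings are related by a sequence of the following operations: choose a vertex $\alpha$ and a nonzero norm $c$ from $k[\sqrt{\delta_\alpha}]$, and multiply each $\delta_\beta$ by $c^{\langle\alpha^\vee,\beta\rangle}$. Over $\RR$ this is a variant of the Reeder puzzles of \cite{BE}.

For $G$ of type $\mathsf E_8$, the group $\Phi$ is the root lattice modulo $2$. There are three classes of such involutions over $\RR$, given by the Weyl group orbits of sizes $1$, $120$ and $135$. There are two classes over every $p$-adic field. Over a number field, a class is determined by its real classes and one quaternion algebra. The essential dimension is $8$.

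Similarly, let $G_0$ be split and adjoint, with $-1$ in its Weyl group. Let $K/k$ be a quadratic extension, $G$ the Weil restriction of $G_{0,K}$, and $X=G/G_0$. The orbits are the $G_0$-torsors split by $K$. All colors are binary with $\alpha\ne\alpha'$. The labels now lie in $k^\times/N_{K/k}K^\times$, and $c$ runs over the reduced norms of the quaternion algebra $(K/k,\delta_\alpha)$. These are the changes of structure constants used in \cite{Cher}.

\subsection{A non-symmetric space}

Let $G=\Spin_{2n+1}$ be split, and let $X$ be the variety of unordered pairs of transversal maximal isotropic subspaces. We take its invariants from \cite[\S\S7.3--7.4]{CFT2}. The short root $\alpha_n$ has type (N), and the other simple roots have type (U). In the standard coordinates,
$$
\Lambda=\ZZ^n+\ZZ\cdot\tfrac12(e_n+e_{n-2}+\cdots).
$$
Here $\Lambda_0$ is the coroot lattice, $E=\{\alpha_n\}$ and $\rho_{\alpha_n}=e_n$. The group $\Phi$ is $(\ZZ/2)^2$ if $n\equiv0,3\pmod4$, and $\ZZ/4$ otherwise. The square class $d$ of $\delta_{\alpha_n}$ is an invariant of the orbit. Let $N_d$ be the group of nonzero norms from $k[\sqrt d]$. Proposition~\ref{prop:split} gives
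$$
X(k)/G(k)\simeq\coprod_{d\in k^\times/k^{\times2}}
\begin{cases}
k^\times/N_d,&n\equiv0,3\pmod4,\\
k^\times/\pm N_d,&n\equiv1,2\pmod4.
\end{cases}
$$
Over $\RR$ there are thus three orbits in the first case and two in the second. The count in \cite[\S7.4]{CFT2} is two for all $n$, but the third orbit can be seen directly. For $n\equiv0,3\pmod4$, the stabilizer in $SO_{n+1,n}(\RR)$ of a pair of complex conjugate subspaces lies in the identity component. So these pairs form two orbits of $G(\RR)$.

\end{document}
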